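\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand\ZZ{{\mathbb Z}}
\newcommand\QQ{{\mathbb Q}}
\newcommand\FF{{\mathbb F}}
\newcommand\PR{{\mathbb P}}
\newcommand\Le{{\mathbb L}}
\newcommand\cO{{\mathscr O}}
\newcommand\cE{{\mathscr E}}
\newcommand\cG{{\mathscr G}}
\newcommand\cH{{\mathscr H}}
\newcommand\cK{{\mathscr K}}
\newcommand\cP{{\mathscr P}}
\newcommand\lra{\longrightarrow}
\newcommand\eps{\varepsilon}
\newcommand\cris{{\rm cris}}
\newcommand\tors{{\rm tors}}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Pic{Pic}
\DeclareMathOperator\Alb{Alb}
\DeclareMathOperator\Lie{Lie}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\Tr{Tr}
\DeclareMathOperator\ab{ab}
\DeclareMathOperator\dlog{dlog}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
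\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Intermediate Jacobians in positive characteristic]
{Polarizations on intermediate Jacobians of threefolds in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Algebraically trivial $1$-cycles on a smooth projective rationally chain
connected threefold $X$ in characteristic $p$ form an abelian variety, which
has a canonical isogeny to its dual. We answer the question whether this
isogeny is a principal polarization, as it is in characteristic zero. It is
always a polarization, and it is principal when $X$ is separably rationally
connected. In general it is not principal: in every characteristic its degree
is unbounded on unirational Fermat threefolds. We compute that degree in terms
of crystalline cohomology.
\end{abstract}

\maketitle

\section{Introduction}

The intermediate Jacobian of a rationally connected complex threefold is a
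principally polarized abelian variety, and most of its applications, beginning
with \cite{CG}, depend on the polarization. Over an algebraically closed field
of characteristic $p>0$ its place is taken by Murre's algebraic representative
$A$ for cycles of codimension two, \cite{Mu}. The variety $A$ is defined by a
universal property, which gives no polarization. For cubic threefolds and
conic bundles in odd characteristic one can identify $A$ with a Prym variety,
see \cite{Be}. Benoist and Wittenberg obtained a canonical principal
polarization for rational threefolds, \cite{BW}. For an arbitrary rationally
chain connected threefold $X$, Achter, Casalaina-Martin and Vial constructed in
\cite{ACMV} a canonical symmetric isogeny $\Theta_X:A\to A^\vee$. They proved
that it is an isomorphism if $X$ is stably rational, and they deduced its
positivity from characteristic zero when $X$ has a suitable lifting. This
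leaves the question whether $\Theta_X$ is always a principal polarization.

In this paper we answer that question. The isogeny $\Theta_X$ is always a
polarization, and its degree measures the difference between the Dieudonn\'e
module of $A$ and the third crystalline cohomology of $X$ (Theorem
\ref{t-degree}). If $X$ is separably rationally connected, the two lattices
coincide and $\Theta_X$ is principal (Theorem \ref{t-src}). No assumption on
$p$, on liftability or on torsion in cohomology is needed. Without separability
the answer is negative. If $d$ divides $p^\nu+1$, the Fermat threefold of
degree $d$ is unirational, but the degree of $\Theta_X$ is at least
$p^{2\binom{d-1}{4}}$, with equality when $d$ divides $p+1$ (Theorem
\ref{t-fermat}).

Up to isogeny, everything is governed by the decomposition of the motive of
$X$ due to Gorchinskiy and Guletski\u\i, \cite{GG}. The difficulty lies in the
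infinitesimal structure of $A$, which neither the rational motive nor the group
$A(k)$ can see. Our main geometric result is that on a separably rationally
connected threefold the space $H^2(X,\Omega^1_X)$ is spanned by infinitesimal
Abel--Jacobi images of families of curves over smooth bases (Proposition
\ref{p-span}). Its proof combines the description of $H^2(X,\Omega^1_X)$ as a
formal tangent space to $CH^2(X)$, which goes back to van der Kallen and Bloch,
\cite{vdK}, \cite{Bl2}, with the method of Graber, Harris and Starr for
removing obstructions by attaching rational curves, \cite{GHS}, \cite{dJS}. The
problem of integrating such formal tangent vectors was studied by Green and
Griffiths in \cite{GrGr}. Generation of integral cohomology by families of
curves was proved for rationally connected complex threefolds, modulo torsion,
by Voisin in \cite{Vo}.

The paper is organized as follows. In Section \ref{s-motive} we recall the
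definitions of $A$ and $\Theta_X$. Positivity is proved in Section
\ref{s-positive}, and the degree is computed in Section \ref{s-lattices}.
Section \ref{s-deform} deals with first order deformations of curves, and in
Section \ref{s-src} we use them to prove principality. The last section
contains the counterexamples.

\section{The algebraic representative and its motive}
\label{s-motive}

Let $k$ be an algebraically closed field of characteristic $p>0$, let $W$ be
its ring of Witt vectors, and let $K=W[1/p]$. The letter $l$ stands for a prime
different from $p$. Throughout, $X$ is a smooth projective threefold over $k$
which is rationally chain connected over an uncountable algebraically closed
extension of $k$. In particular, $X$ is uniruled, $\Alb(X)=0$, and
$CH_0(X_\Omega)=\ZZ$ for every algebraically closed field $\Omega\supset k$.

Let $A^2(X)\subset CH^2(X)$ be the group of algebraically trivial classes with
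integral coefficients. A homomorphism from $A^2(X)$ to the points of an abelian
variety is {\it regular} if it turns every algebraic family of such classes
over a smooth variety into a morphism. There is a universal regular
homomorphism
$$
\phi:A^2(X)\lra A(k),
$$
see \cite{Mu} and \cite{Ka}. Under our assumption on $X$ it is bijective, see
\cite[Theorem 1]{BS} and \cite[\S 2]{BW}.

By a {\it family} we mean a pair $(T,Z)$, where $T$ is a smooth projective
curve and $Z\in CH^2(T\times X)$. We allow $T$ to be disconnected, so that
finitely many families can be joined into one. The Jacobian $J_T=\Pic^0(T)$ is
identified with its dual by the principal polarization. A family gives a
homomorphism of abelian varieties
$$
f_Z=\phi\circ Z_*:J_T\lra A .
$$
We write $Z^*$ for the action of the transpose of $Z$.

For an abelian variety $B$ put $D(B)=H^1_\cris(B^\vee/W)$. This Dieudonn\'e
module is covariant in $B$, and
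$$
D(B)/VD(B)=\Lie(B),\qquad D(J_T)=H^1_\cris(T/W).
$$
There is a functorial splitting $D(B)=D(B)^c\oplus D(B)^e$, where $V$ is
topologically nilpotent on $D(B)^c$ and bijective on
$D(B)^e=T_pB\otimes W$. We also put
$$
H=H^3_\cris(X/W)/\tors .
$$
The cup product is unimodular on $H$ and on $H^3(X,\ZZ_l(2))/\tors$.

\begin{lemma}
\label{l-motive}
The following is true.
\begin{enumerate}
\item Every element of $\Hom(J_T,A)\otimes\QQ$ is a rational multiple of
some $f_Z$.
\item There are unique isomorphisms
$$
\iota:V_lA\lra H^3(X,\QQ_l(2)),\qquad \iota:D(A)_K\lra H_K
$$
such that $\iota\circ f_Z=Z_*$ for all families. The second one takes $V$ to
$p^2F^{-1}$, where $F$ is the Frobenius on $H$.
\item There is a unique symmetric quasi-isogeny $\Theta_X:A\to A^\vee$ such
that
\begin{equation}
\label{e-theta}
f_{Z'}^\vee\circ\Theta_X\circ f_Z=-Z'^*\circ Z_*:J_T\lra J_{T'}
\end{equation}
for all families $(T,Z)$ and $(T',Z')$. Up to sign, $\iota$ identifies its
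Riemann forms with the cup products.
\end{enumerate}
\end{lemma}

\begin{proof}
We use contravariant Chow motives with rational coefficients. By
\cite[Theorem 8]{GG}, the motive $M(X)$ is a direct sum of powers of the
Lefschetz motive $\Le$ and of $M^1(B)\otimes\Le$ for some abelian variety $B$.
Clear denominators in the projection onto the last summand and in its
inclusion. The projection gives a regular homomorphism
$A^2(X)\to B^\vee(k)$, hence a homomorphism $A\to B^\vee$. The inclusion gives
a homomorphism $B^\vee\to A$. The Lefschetz summands contribute nothing to the
divisible group $A^2(X)$, so both compositions are multiplications by a
non-zero integer. Thus $A$ is isogenous to $B^\vee$.

Morphisms between Picard motives are the homomorphisms of Picard varieties
tensored with $\QQ$, \cite[Proposition 4.5]{Sch}. We can therefore write the
inclusion of the summand as
$$
i:M^1(A^\vee)\otimes\Le\lra M(X),
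$$
in such a way that the component $M^1(T)\to M^1(A^\vee)$ of any $Z$ is $f_Z$.
This proves (1), and the realizations of $i$ give (2). The composition of $i$
with its transpose is a morphism $M^1(A^\vee)\otimes\Le\to M^1(A)\otimes\Le$,
which we define to be $-\Theta_X$. It realizes the cup product, so it is
invertible, and (\ref{e-theta}) can be checked on $l$-adic cohomology. The
uniqueness assertions hold because some $f_Z$ is surjective.
\end{proof}

The description by the cup product shows that $\Theta_X$ is the homomorphism
considered in \cite{BW} and \cite{ACMV}. With our sign, if $X$ is the blow-up
of $\PR^3$ along a smooth curve $C$, then $\Theta_X$ is the principal
polarization of $J_C$.

\section{Positivity}
\label{s-positive}

The next proposition follows from the Hodge index theorem for surfaces by a
count of signatures.

\begin{proposition}
\label{p-positive}
A positive multiple of $\Theta_X$ is a polarization.
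\end{proposition}

\begin{proof}
Choose a connected curve $T$ and a surjection $f_0:J_T\to A$. For a smooth
projective variety $Y$, let $N^i(Y)$ be the image of the first K\"unneth
projector of $T$ acting on rational cycles of codimension $i$ on $T\times Y$
modulo numerical equivalence. The spaces $N^i(Y)$ and $N^{\dim Y+1-i}(Y)$ are
dual to each other, and
$$
N^1(Y)=\Hom(\Alb(Y),J_T)\otimes\QQ .
$$
If $Y$ is a curve, the intersection form on $N^1(Y)$ is negative definite. We
claim that the intersection form on $N^2(X)$ is positive definite.

As $X$ is uniruled, there is a dominant rational map
$S\times\PR^1\dashrightarrow X$, where $S$ is a smooth projective surface. By
Abhyankar's principalization theorem, valid on smooth threefolds in every
characteristic (see \cite{Cu}), it becomes a morphism $g:Y\to X$ after a
sequence of blow-ups of points and smooth curves. Put
$m=\dim N^1(S)=\dim N^1(Y)$. The space $N^2(S\times\PR^1)$ is the direct sum of
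two isotropic subspaces of dimension $m$, isomorphic to $N^2(S)$ and $N^1(S)$.
Blowing up a point does not change $N^2$. Blowing up a curve $C$ adds an
orthogonal summand $N^1(C)$ with the sign of the form reversed. Hence the
negative index of $N^2(Y)$ is $m$.

Let $h$ be a very ample divisor on $X$, and put $L=g^*h$. The class $L^2$ is
represented by an effective cycle $\sum m_j\Gamma_j$. A non-zero element
$\delta\in N^1(Y)$ corresponds, after scaling, to a non-constant morphism
$\psi:Y\to J_T$. If $\tilde\Gamma_j$ is the normalization of $\Gamma_j$, then
$$
(\delta\cdot L)^2=\sum m_j\,(\delta|_{T\times\tilde\Gamma_j})^2\le 0,
$$
with equality only if $\psi$ contracts all the $\Gamma_j$. In that case
$\psi^*\theta\cdot L^2=0$ for every divisor $\theta$ on $J_T$. But this number
is positive if $\theta$ is effective, does not contain $\psi(Y)$, and passes
through the image of a point at which $g$ is quasi-finite. Thus
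$L\cdot N^1(Y)$ is negative definite of dimension $m$, and its orthogonal
complement is positive definite. Since $N^1(X)=0$, the projection formula shows
that this complement contains $g^*N^2(X)$. The claim follows.

For $Z\in N^2(X)$, the Lefschetz formula and (\ref{e-theta}) give
$$
Z\cdot Z=-\Tr(Z^*Z_*\,|\,V_lJ_T)=\Tr(f_Z^\vee\Theta_Xf_Z\,|\,V_lJ_T).
$$
Put $\mu=f_0^\vee\Theta_Xf_0$. By Lemma \ref{l-motive}(1) we have
$\Tr(e^\vee\mu e)\ge0$ for all $e\in\End(J_T)\otimes\QQ$. The element $\mu$ is
fixed by the Rosati involution, so its eigenvalues are real. Taking for $e$
polynomials in $\mu$, we see that they are non-negative. This means that the
divisor class of $\mu$ is nef. Then so is the divisor class of $\Theta_X$, and
a non-degenerate nef class on an abelian variety is ample.
\end{proof}

\section{Lattices in the third cohomology}
\label{s-lattices}

The universal property of $A$ has the following infinitesimal consequence.

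\begin{lemma}
\label{l-smooth}
There is a family $(T,Z)$ such that $df_Z:\Lie(J_T)\to\Lie(A)$ is surjective.
\end{lemma}

\begin{proof}
Let $\mathfrak h\subset\Lie(A)$ be the sum of the images of all the maps
$df_Z$. It is the image of one of them, so it is a restricted Lie subalgebra.
Let $\rho:A\to A''$ be the quotient by the corresponding subgroup scheme of
height one. Then $\ker(d\rho)=\mathfrak h$. Let $A'$ be the abelian variety
whose Frobenius twist is $A''$, and let ${\rm Fr}:A'\to A''$ be the relative
Frobenius. It is bijective on $k$-points.

We claim that ${\rm Fr}^{-1}\circ\rho\circ\phi$ is regular. Let $f:S\to A$ be
the morphism given by a cycle on $S\times X$, where $S$ is smooth. Every
tangent vector of $S$ is tangent to a smooth locally closed curve, and the
restriction of the cycle to that curve extends to its smooth completion. Hence
$df$ takes values in the translates of $\mathfrak h$, and $d(\rho f)=0$. As $S$
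is smooth, $\rho f$ factors through ${\rm Fr}$, which proves the claim.

By the universality and surjectivity of $\phi$, the isogeny $\rho$ factors
through ${\rm Fr}$. Thus $d\rho=0$ and $\mathfrak h=\Lie(A)$.
\end{proof}

For every prime $r$, including $r=p$, there are homomorphisms
$$
\lambda^i_r:CH^i(Y)\{r\}\lra H^{2i-1}(Y,\QQ_r/\ZZ_r(i)),
$$
defined on $r$-primary torsion for smooth projective varieties $Y$. They
commute with correspondences, $\lambda^1_r$ is the Kummer isomorphism, and
$\lambda^2_r$ is injective. For $r\ne p$ see \cite{Bl1} and \cite{MS}. For
$r=p$ see \cite[Chapter III]{GS}; here
$H^j(Y,\ZZ/p^n(i))=H^{j-i}_{\acute et}(Y,W_n\Omega^i_{Y,\log})$. In both cases
the Tate module of $H^j(Y,\QQ_r/\ZZ_r(i))$ is $H^j(Y,\ZZ_r(i))/\tors$.

\begin{lemma}
\label{l-lattices}
We have $\iota(T_lA)=H^3(X,\ZZ_l(2))/\tors$ and $\iota(D(A))\subset H$.
\end{lemma}

\begin{proof}
The first assertion is known, see \cite{BW}, and we recall the argument. For
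any prime $r$, the map $\lambda^2_r\circ\phi^{-1}$ induces a homomorphism
$$
T_rA\lra H^3(X,\ZZ_r(2))/\tors
$$
with torsion-free cokernel. Its composition with $f_Z$ is $Z_*$. For $r=l$ it
therefore coincides with $\iota$, and it is bijective because $\iota$ is a
rational isomorphism.

For $r=p$, its composition with the natural map $H^3(X,\ZZ_p(2))/\tors\to H$
coincides with $\iota$ for the same reason. Thus $\iota(D(A)^e)\subset H$.
Take now a family as in Lemma \ref{l-smooth}. The map $D(J_T)^c\to D(A)^c$ is
surjective modulo $V$, hence surjective. Therefore
$\iota(D(A)^c)\subset Z_*H^1_\cris(T/W)\subset H$.
\end{proof}

From now on we identify $D(A)$ with its image in $H$. It contains
$Z_*H^1_\cris(T/W)$ for every family $(T,Z)$.

\begin{theorem}
\label{t-degree}
Let $X$ be a smooth projective rationally chain connected threefold over $k$.
Then $\Theta_X$ is a polarization of degree $p^{2s}$, where $s$ is the length
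of the $W$-module $H/D(A)$.
\end{theorem}

\begin{proof}
By Lemma \ref{l-lattices}, the Riemann form of $\Theta_X$ is unimodular on
every $T_lA$ and integral on $D(A)$. So $\Theta_X$ is an isogeny, and its
degree is $p^n$, where $n$ is the length of $D(A)^*/D(A)$ and $D(A)^*$ is the
dual lattice. The inclusions $D(A)\subset H=H^*\subset D(A)^*$ give $n=2s$. It
remains to apply Proposition \ref{p-positive}.
\end{proof}

\section{First order deformations of curves}
\label{s-deform}

Put $X_\eps=X\times\Spec(k[\eps])$, where $\eps^2=0$. Contraction with
$\partial/\partial\eps$ followed by reduction modulo $\eps$ is an
$\cO_{X_\eps}$-linear map
$$
\partial:\Omega^2_{X_\eps/k}\lra\Omega^1_X .
$$

Let $C\subset X$ be a curve which is a local complete intersection. A section
$v\in H^0(C,N_C)$ of its normal bundle defines a subscheme of $X_\eps$ with
local equations $t_1+\eps v_1$ and $t_2+\eps v_2$. Applying $\partial$ to the
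fundamental class of that subscheme in local cohomology, we get an element of
$H^2_C(X,\Omega^1_X)=H^0(X,\cH^2_C(\Omega^1_X))$, given locally by the
generalized fraction
$$
\left[\frac{v_1dt_2-v_2dt_1}{t_1\,t_2}\right].
$$
We denote its image in $H^2(X,\Omega^1_X)$ by $\ab(v)$. Since $\Omega^1_X$ has
depth three at closed points, a section of $\cH^2_C(\Omega^1_X)$ is determined
by its germs at the generic points of $C$.

Let $I\subset H^2(X,\Omega^1_X)$ be the sum of the subspaces
$Z_*H^1(T,\cO_T)$ over all families.

\begin{lemma}
\label{l-unobstructed}
If $C$ is reduced and $H^1(C,N_C)=0$, then $\ab(v)\in I$ for all $v$.
\end{lemma}

\begin{proof}
The Hilbert scheme of $X$ is smooth at $C$. Hence there are a smooth projective
curve $T$, a subscheme $Z\subset T\times X$ flat over $T$, and a tangent vector
$\tau:\Spec(k[\eps])\to T$ inducing the deformation $v$. Near the fibre $C$ the
scheme $Z$ is a reduced local complete intersection, and its Hodge cycle class
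is its fundamental class in local cohomology. So
$\ab(v)=\partial(\tau^*[Z])$.

The only K\"unneth component of $[Z]$ which contributes is the one in
$H^0(T,\Omega^1_T)\otimes H^2(X,\Omega^1_X)$. Write it as
$\sum\omega_j\otimes u_j$, where the $\omega_j$ form a basis. Then
$\ab(v)=\pm\sum\omega_j(\tau)u_j$, and the $u_j$ span $Z_*H^1(T,\cO_T)$ by
Serre duality.
\end{proof}

Next we represent all classes by deformations which may be obstructed.

\begin{lemma}
\label{l-bundle}
Assume that $H^3(X,\cO_X)=0$. For every $u\in H^2(X,\Omega^1_X)$ there is a
class $\xi\in K_0(X_\eps)$ of rank zero and with trivial determinant whose
Hodge Chern class satisfies $\partial c_2(\xi)=u$.
\end{lemma}

\begin{proof}
We first repeat a part of the computation in \cite{vdK}, in a form which
includes $p=2$. The Dennis--Stein symbols in $K_2$ of a local ring satisfy
$$
\langle x,y\rangle=\langle y,x\rangle^{-1},\quad
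\langle x,y\rangle\langle x,z\rangle=\langle x,y+z-xyz\rangle,\quad
\langle x,yz\rangle=\langle xy,z\rangle\langle xz,y\rangle ,
$$
and $\dlog\langle x,y\rangle=\pm\,dx\wedge dy/(1-xy)$. Let
$\cG\subset\cK_{2,X_\eps}$ be the Zariski subsheaf generated by the symbols
$\langle a\eps,b\rangle$ and $\langle a\eps,\eps\rangle$, where
$a,b\in\cO_X$. The relations show that $a\mapsto\langle a\eps,\eps\rangle$ is a
homomorphism, and that its image $\cP$ contains
$\langle a\eps,b\eps\rangle=\langle ab\eps,\eps\rangle$. They also show that,
modulo $\cP$, the symbol $\langle a\eps,b\rangle$ is additive in $a$ and in $b$
and satisfies the Leibniz rule. Thus $a\,db\mapsto\langle a\eps,b\rangle$
defines a surjection $\Omega^1_X\to\cG/\cP$. On the other hand,
$\partial\dlog$ kills $\cP$ and sends $\langle a\eps,b\rangle$ to
$\pm a\,db$. We obtain an exact sequence
$$
\cO_X\lra\cG\stackrel{\partial\dlog}{\lra}\Omega^1_X\lra0 .
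$$
The functor $H^3(X,-)$ is right exact, so $H^3(X,\cP)=0$. Hence
$u=\partial\dlog(\eta)$ for some $\eta\in H^2(X_\eps,\cK_2)$.

Consider the descent spectral sequence
$H^i(X_\eps,\cK_j)\Rightarrow K_{j-i}(X_\eps)$ of
\cite[Theorem 10.3]{TT}. As $X_\eps$ has dimension three, no differential
leaves $H^2(X_\eps,\cK_2)$. So $\eta$ is represented by a class
$\xi\in K_0(X_\eps)$ in the second step of the filtration, that is, of rank
zero and with trivial determinant. The universal second Hodge Chern class is a
morphism of simplicial sheaves $BGL^+\to K(\Omega^2,2)$ which induces
$\pm\dlog$ on $\pi_2$, see \cite[\S 2]{Gi}. By the naturality of the spectral
sequence, $c_2(\xi)=\pm\dlog(\eta)$. It remains to change the sign of $\xi$ if
necessary.
\end{proof}

\begin{lemma}
\label{l-curve}
Assume that $H^3(X,\cO_X)=0$, and let $U\subset X$ be a dense open subset.
Every non-zero $u\in H^2(X,\Omega^1_X)$ is equal to $\ab(v)$, where
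$v\in H^0(C,N_C)$ and $C\subset X$ is a smooth curve all of whose components
meet $U$.
\end{lemma}

\begin{proof}
Let $\cO(1)$ be the pull-back to $X_\eps$ of an ample line bundle on $X$. Every
vector bundle on $X_\eps$ is a quotient of a sum of copies of some $\cO(-m)$.
So the class from Lemma \ref{l-bundle} can be written as
$\xi=[\cE]-r[\cO(-m)]$, where $\cE$ is a vector bundle of rank $r\ge2$. The
class $c_2(\xi)$ does not change under twisting, and $\partial$ kills classes
pulled back from $X$. Hence $\partial c_2(\cE(n))=u$ for all $n$.

Take $n$ so large that $\cE(n)$ is globally generated, the bundle
$E=\cE(n)|_X$ has $H^1(X,E)=0$, and the sections of $E$ generate its $1$-jets
at every point. Choose $r-1$ general sections of $E$. The usual dimension count
on $1$-jets is valid in any characteristic. It shows that their rank is
everywhere at least $r-2$, and that their degeneracy scheme $C$ is a smooth
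curve, possibly empty, with finitely many points outside $U$. Lift the sections
to $\cE(n)$. Their degeneracy scheme is locally given by two equations lifting
those of $C$, so it is a first order deformation $v$ of $C$.

Extend the lifted sections to a generating set. We get a morphism from $X_\eps$
to a Grassmannian, under which the deformation is the inverse image of the
special Schubert variety representing $c_2$. The morphism avoids the singular
locus of that variety. Pulling back its fundamental class in local cohomology,
we see that the fundamental class of the deformation maps to $c_2(\cE(n))$.
Therefore $\ab(v)=u$.
\end{proof}

\begin{proposition}
\label{p-span}
If $X$ is separably rationally connected, then $I=H^2(X,\Omega^1_X)$.
\end{proposition}

\begin{proof}
We have $H^0(X,\Omega^i_X)=0$ for $i>0$ by \cite[IV.3.8]{Ko}, so that
$H^3(X,\cO_X)=0$. Let $U$ be a dense open subset covered by very free rational
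curves.

Suppose we are given a point $x\in U$, a plane $\Pi\subset T_xX$ and a curve
$\Gamma\subset X$. Then there is a smooth very free rational curve $R$ through
$x$ with $T_xR\not\subset\Pi$ and $R\cap\Gamma\subset\{x\}$. Indeed, composing
with a self-map of $\PR^1$, we find $f:\PR^1\to X$ with $f(0)=x$ such that all
summands of $f^*T_X$ have degree at least three. A general deformation of $f$
fixing $f(0)$ has general derivative at $0$, is an embedding, and avoids
$\Gamma$ away from $0$, see \cite[II.3.7, II.3.14]{Ko}.

By Lemma \ref{l-curve} it is enough to treat the class $\ab(v)$, where $C$ is
smooth and all its components meet $U$. Attach to $C$ disjoint curves
$R_1,\dots,R_n$ as above, where $R_j$ meets $C$ only at one point $x_j$ and is
not tangent to it. Let $C'$ be the resulting nodal curve. The sheaf
$N_{C'}|_C$ consists of the sections of $N_C$ with at most simple poles at the
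$x_j$ in the directions $T_{x_j}R_j$, \cite[\S 2]{GHS}. So $H^1(C,N_{C'}|_C)$
is dual to the space
$$
\{\sigma\in H^0(C,N_C^\vee\otimes\omega_C)\;:\;
\sigma(x_j)\hbox{ vanishes on }T_{x_j}R_j\hbox{ for all }j\}.
$$
If this space contains $\sigma\neq0$, we can decrease its dimension by
attaching one more curve at a new point $x\in C\cap U$ with $\sigma(x)\ne0$,
taking $\Pi=\ker\sigma(x)$. Thus we may assume that $H^1(C,N_{C'}|_C)=0$.

The bundle $N_{C'}|_{R_j}$ contains the globally generated bundle $N_{R_j}$ as
a subsheaf of the same rank, so $H^1(R_j,N_{C'}|_{R_j}(-x_j))=0$. The exact
sequence
$$
0\lra\bigoplus_jN_{C'}|_{R_j}(-x_j)\lra N_{C'}\lra N_{C'}|_C\lra0
$$
gives $H^1(C',N_{C'})=0$.

Lift $v(x_j)$ to a vector $\tau_j\in T_{x_j}X$, and choose
$w_j\in H^0(R_j,N_{R_j})$ whose value at $x_j$ is the image of $\tau_j$. Near
$x_j$, both $v$ and $w_j$ lift to sections of $T_X$ along the respective
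branches with value $\tau_j$ at $x_j$. These glue to a local section of
$T_X|_{C'}$. Hence there is $v'\in H^0(C',N_{C'})$ which agrees with $v$ and
the $w_j$ away from the nodes. Comparing germs at the generic points of $C'$,
we get
$$
\ab(v)=\ab(v')-\sum_j\ab(w_j).
$$
All terms on the right belong to $I$ by Lemma \ref{l-unobstructed}.
\end{proof}

\section{Separably rationally connected threefolds}
\label{s-src}

In this section $X$ is separably rationally connected. We apply Proposition
\ref{p-span} twice, first to the connected part of the $p$-divisible group of
$A$, and then, in dual form, to its \'etale part. Let $H_K=H_K^c\oplus H_K^e$
be the splitting induced by that of $D(A)$.

\begin{lemma}
\label{l-connected}
We have $H=D(A)^c\oplus(H\cap H_K^e)$.
\end{lemma}

\begin{proof}
Let $\mathscr N^2\subset W\Omega^\bullet_X$ be the second step of the Nygaard
filtration. The Frobenius is divisible by $p^2$ as a map
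$\mathscr N^2\to W\Omega_X^\bullet$, and there is a distinguished triangle
$$
\cO_X\lra W\Omega^\bullet_X/\mathscr N^2\lra\Omega_X^{\le1},
$$
where $\Omega^{\le1}_X$ is the complex $\cO_X\to\Omega^1_X$, see
\cite[\S 8.1]{BMS}. Since $H^3(X,\cO_X)=0$, we have the following two facts.
\begin{itemize}
\item A class in $H^3_\cris(X/W)$ with zero image in $H^3(X,\Omega^{\le1}_X)$
comes from $H^3(X,\mathscr N^2)$, so its Frobenius is divisible by $p^2$.
\item The map $H^2(X,\Omega^1_X)\to H^3(X,\Omega^{\le1}_X)$ is surjective.
\end{itemize}

Let $x\in H^3_\cris(X/W)$. By the second fact and Proposition \ref{p-span}, the
image of $x$ in $H^3(X,\Omega^{\le1}_X)$ is that of $Z_*\bar w$ for some family
$(T,Z)$ and some $\bar w\in H^1(T,\cO_T)$. Lift $\bar w$ to
$w\in H^1_\cris(T/W)$. The de Rham class of $Z$ comes from
$H^4(T\times X,\Omega^{\ge2})$ and lifts its Hodge class. So $x-Z_*w$ has zero
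image in $H^3(X,\Omega^{\le1}_X)$. Recalling that $V=p^2F^{-1}$ on $H_K$, we
get from the first fact that
$$
H\subset D(A)+VH .
$$

Let $H'$ be the projection of $H$ to $H^c_K$. Then $H'\subset D(A)^c+V^nH'$ for
all $n$. As $V$ is topologically nilpotent on $H_K^c$, it follows that
$H'\subset D(A)^c$. Since $D(A)^c\subset H$, this proves the lemma.
\end{proof}

\begin{lemma}
\label{l-etale}
The kernel of $\Theta_X$ has no $k$-points of order $p$.
\end{lemma}

\begin{proof}
Let $a\in A^2(X)$ be such that $pa=0$ and $\Theta_X\phi(a)=0$. Since $a$ comes
from a point of some Jacobian, (\ref{e-theta}) gives $Z^*a=0$ in $J_T(k)$ for
every family $(T,Z)$.

The class $\lambda^2_p(a)$ is killed by $p$, so it is the image of a class
$$
\alpha\in H^3(X,\ZZ/p(2))=H^1_{\acute et}(X,\Omega^2_{X,\log}).
$$
The map $H^1(T,\ZZ/p(1))\to H^1(T,\QQ_p/\ZZ_p(1))$ is injective, and it sends
$Z^*\alpha$ to $\lambda^1_p(Z^*a)=0$. Thus $Z^*\alpha=0$. The actions of
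correspondences on logarithmic and on Hodge cohomology are compatible,
\cite{Gr}. So the image of $\alpha$ in $H^1(X,\Omega^2_X)$ is killed by all the
maps
$$
Z^*:H^1(X,\Omega^2_X)\lra H^0(T,\Omega^1_T).
$$
By Serre duality that image is orthogonal to $I$, and hence it is zero by
Proposition \ref{p-span}.

Consider the exact sequences of \'etale sheaves
$$
0\to\Omega^2_{X,\log}\to\Omega^2_{X,{\rm cl}}
\stackrel{1-C}{\lra}\Omega^2_X\to0,\qquad
0\to\Omega^2_{X,{\rm cl}}\to\Omega^2_X\to d\Omega^2_X\to0,
$$
where $C$ is the Cartier operator on closed forms. As $H^0(X,\Omega^2_X)$ and
$H^0(X,\Omega^3_X)$ vanish, they show that
$H^1_{\acute et}(X,\Omega^2_{X,\log})$ injects into $H^1(X,\Omega^2_X)$. So
$\alpha=0$, and $a=0$ by the injectivity of $\lambda^2_p$.
\end{proof}

\begin{theorem}
\label{t-src}
Let $X$ be a smooth projective separably rationally connected threefold over
$k$. Then $\Theta_X$ is a principal polarization, and
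$D(A)=H^3_\cris(X/W)/\tors$.
\end{theorem}

\begin{proof}
By Theorem \ref{t-degree}, $\Theta_X$ is a polarization whose kernel is a
finite group scheme of $p$-power order. Lemma \ref{l-connected} shows that the
local-local part of $D(A)$ is a direct summand of $H$, with a complement on
which $F$ has only the slopes $1$ and $2$. By comparison of slopes this
decomposition is orthogonal. So the Riemann form is unimodular on the
local-local part, and $\ker(\Theta_X)$ is the product of an \'etale group and a
group of multiplicative type. The two factors are Cartier dual to each other
because $\Theta_X$ is symmetric. The \'etale one is trivial by Lemma
\ref{l-etale}. Hence $\Theta_X$ is principal, and $D(A)=H$ by Theorem
\ref{t-degree}.
\end{proof}

\begin{corollary}
If $X$ is separably unirational, for example stably rational, then
$(A,\Theta_X)$ is a principally polarized abelian variety.
\end{corollary}

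\begin{proof}
Separably unirational varieties are separably rationally connected.
\end{proof}

\section{Applications to Fermat threefolds}
\label{s-fermat}

Let $X_d\subset\PR^4$ be the hypersurface $x_0^d+\dots+x_4^d=0$, and let $q$ be
a power of $p$. The following observation goes back to Shioda, \cite{Sh}.

\begin{lemma}
\label{l-unirational}
If $d$ divides $q+1$, then $X_d$ is unirational.
\end{lemma}

\begin{proof}
As $X_{q+1}$ maps onto $X_d$, we may assume that $d=q+1$. Put
$h(x,y)=\sum x_i^qy_i$, and choose a line on $X_d$ spanned by points $P_0,P_1$
over $\FF_{q^2}$. If $P=P_0+sP_1$ and $h(P,Q)=0$, then
$$
h(\lambda P+\mu Q,\lambda P+\mu Q)=\mu^q(\lambda h(Q,P)+\mu h(Q,Q)).
$$
Sending a line tangent to $X_d$ at $P$ to its residual point of intersection,
we get a rational map to $X_d$ from a $\PR^2$-bundle over $\PR^1$. For a
general $Q\in X_d$, the equation $h(P,Q)=0$ has the solution
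$s^q=-h(P_0,Q)/h(P_1,Q)$. Then $s\notin\FF_{q^2}$, which means that
$h(Q,P)\ne0$. So $Q$ is the residual point of the line $PQ$, and the map is
dominant.
\end{proof}

\begin{theorem}
\label{t-fermat}
Let $X=X_d$, where $d$ divides $q+1$. Then
$$
\deg(\Theta_X)\ge p^{2\binom{d-1}{4}},
$$
and equality holds if $d$ divides $p+1$. In particular, $\Theta_X$ is not
principal when $d\ge5$.
\end{theorem}

\begin{proof}
For a free $W$-module $P$ with a Frobenius $F$, put
$$
P^+=\{x\in P\;:\;Fx\in pP\}.
$$
The crystalline cohomology of a smooth hypersurface has no torsion, and its
Hodge spectral sequence degenerates. By Mazur's theorem,
\cite[Theorem 8.26]{BO}, we have $H/H^+\cong H^3(X,\cO_X)$, and this space has
dimension $\binom{d-1}{4}$. The restriction of $F$ to $D(A)$ is $p$ times the
Frobenius of that Dieudonn\'e module, so $D(A)\subset H^+$. The inequality now
follows from Theorem \ref{t-degree}.

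Suppose that $d$ divides $p+1$. We have to show that $H^+$ is spanned by the
images $Z_*H^1_\cris(T/W)$. Let $C$ be the Fermat curve of degree $d$. The
inductive structure of Fermat varieties, \cite{SK}, gives a dominant rational
map $C^3\dashrightarrow X$ of degree $d^2$. Resolve it by blow-ups of points
and smooth curves to a morphism $g:Y\to X$. As $g_*g^*=d^2$ is a unit in $W$,
we have $H^+=g_*H^3_\cris(Y/W)^+$. The summands of $H^3_\cris(Y/W)$ coming from
the blow-ups are spanned by families of curves on $Y$. So are the K\"unneth
summands of $H^3_\cris(C^3/W)$ other than $P^{\otimes3}$, where
$P=H^1_\cris(C/W)$. It remains to treat $(P^{\otimes3})^+$.

The curve $C$ is a quotient of the Hermitian curve of degree $p+1$, so its
Frobenius over $\FF_{p^2}$ acts on $P$ as $-p$. Thus the cohomology of $C$ over
$W(\FF_{p^2})$ is a torsion-free, hence free, module over the maximal
quaternion order generated by $W(\FF_{p^2})$ and $F$. In other words, $P$ has a
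basis $e_j,f_j$ with
$$
Fe_j=f_j,\qquad Ff_j=-pe_j .
$$
It follows that $(P^{\otimes n})^+$ is spanned by $pP^{\otimes n}$ and the
monomials containing at least one $f_j$. In particular, $(P^{\otimes3})^+$ is
the sum of $(P^{\otimes2})^+\otimes P$ and its images under permutations of the
factors.

The same formulas show that $F/p$ is bijective on $(P^{\otimes2})^+$. So this
module is spanned by elements satisfying $Fx=px$. By the $p$-adic form of
Tate's theorem on endomorphisms of abelian varieties over finite fields,
\cite{WM}, it is then spanned by the $P^{\otimes 2}$-components of divisors on
$C\times C$. Each such component is itself the class of a divisor $\gamma$.
Finally, $\gamma\otimes P$ is the image of $H^1_\cris(C/W)$ under the family
$t\mapsto\gamma\times t$. This completes the proof.
\end{proof}

For example, the Fermat quintic threefold is a counterexample whenever $p\ne5$
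and $p\not\equiv1\pmod5$. If $p\equiv4\pmod5$, its polarization has degree
exactly $p^2$. Taking $d=q+1$ and letting $q$ grow, we see that the degree of
$\Theta_X$ is unbounded in every positive characteristic.

\end{document}
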